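\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title{Free energies of Boltzmann machines: self-averaging at the scale $N^{1/3}$\\ for Gaussian and Boolean weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A restricted Boltzmann machine (RBM) with $N$ binary visible units and $\alpha N$ Gaussian hidden units has the same partition function $Z$ as the Hopfield model. The limit of its free energy has recently been identified. At low temperature, however, the available bound on the variance of $\ln Z$ is still the classical $O(N)$. We lower this bound by a power of $N$.

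For Gaussian weights we prove that $\Var\ln Z\le CN^{2/3}(\ln N)^{1/3}$ at every load and temperature, with tails $\exp(-cx^{3/2})$ on the corresponding scale. For Boolean weights we prove the same throughout the phase without equilibrium retrieval. In that phase the two expected values of $\ln Z$ differ by $O(1)$. We also show that the phase contains every temperature once $\alpha>(\pi/2-1)^2$. For machines with bounded symmetric units the variance is $O(N^{2/3})$, with no restriction on load or temperature.

These results follow from a dimension-free concentration inequality, with optimal exponent, for convex functions of a Gaussian matrix that are invariant under sign changes of rows and columns. We prove it by studying the ground state of a matrix-valued Schr\"odinger operator on the space of the weights.
\end{abstract}

\section{Introduction: self-averaging in a nutshell}

A restricted Boltzmann machine consists of two layers of units, with links only between the layers. When the weights on the links are random, the machine is a bipartite spin glass. If the visible units are binary and the hidden ones are Gaussian, integrating out the hidden layer gives the Hopfield model, with the weights as stored patterns \cite{BBSC}. Statistical mechanics describes the machine through its quenched free energy, which is an average over the weights. To know how well this describes a single machine, one has to bound the fluctuations from sample to sample.

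Agliari, Barra and Tirozzi \cite{ABT} studied this machine with Boolean and with Gaussian weights. Their first main theorem is the self-averaging of the free energy, and their martingale argument gives $\Var\ln Z=O(N)$. They also computed the annealed and replica symmetric approximations, and argued that the noise due to the non-retrieved patterns does not depend on the law of the weights. The approximations have since been superseded by an exact formula for the limit \cite{Ali,CCM}. For self-averaging there has been no comparable progress at low temperature, and the recent bound of Barra and Durante \cite{BD} is again $O(N)$. We know of no bound $o(N)$ in the literature for the spin-glass phase of this model.

We obtain a polynomial improvement for both machines of \cite{ABT}.
\begin{itemize}
\item \emph{RBMs with Gaussian links.}

At every load $\alpha$ and inverse temperature $\beta$, the fluctuations of $\ln Z$ are at most of order $N^{1/3}(\ln N)^{1/6}$, and on this scale their tails are bounded by $Ce^{-cx^{3/2}}$ (Theorem~\ref{thm:G}).

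The underlying idea is as follows. Fluctuations are large only if the matrix of correlations between the layers keeps a large singular value after some noise is added to the weights. We use this matrix as the potential of a Schr\"odinger operator on the space of the weights. Changing the signs of all units, one after the other, restores the weights and multiplies the wave function by $-1$. Hence some ground state is odd with respect to one unit. A ground state can depend only weakly on the weights of a single unit, and the two facts together force the ground-state energy to be close to zero. This excludes large singular values, and it yields a general concentration inequality (Theorem~\ref{thm:main}).

\item \emph{RBMs with Boolean links.}

The same estimates hold whenever the variational formula of \cite{Ali} is maximized only at zero retrieval field. In that phase the expected values of $\ln Z$ for the two machines differ by $O(1)$ (Theorem~\ref{thm:B}). The phase contains the strip $\beta\le1$, and we show that it also contains all temperatures when $\alpha>(\pi/2-1)^2\approx0.326$ (Proposition~\ref{prop:region}).

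Here the idea is to replace the Boolean weights by Gaussian ones, one at a time, and to absorb each error into a quartic term of the Hamiltonian. Rotation invariance then shows that this term has a bounded cost.
\end{itemize}

\emph{Summary of the paper:} Section~\ref{sec:overview} defines the model and recalls what is known. Sections~\ref{sec:G} and~\ref{sec:B} treat Gaussian and Boolean weights. Section~\ref{sec:signal} locates the phase without retrieval and treats bounded units, and Section~\ref{sec:concl} concludes. The two longer proofs, those of Theorem~\ref{thm:main} and Proposition~\ref{prop:nocond}, are in the Appendices.

\section{A quick overview on the free energy}\label{sec:overview}

We write $|\cdot|$ for the Euclidean norm of a vector or a matrix, $\|\cdot\|_\op$ for the operator norm and $\|\cdot\|_*$ for the sum of the singular values. The standard Gaussian measure, in any dimension, is $\gamma$.

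\begin{Definition}
For a weight matrix $\xi=(\xi_i^\mu)\in\R^{P\times N}$, the partition function is
\begin{equation}\label{eq:Z}
Z=\sum_{\sigma\in\{\pm1\}^N}\int_{\R^P}d\gamma(z)\,e^{\sqrt{\beta/N}\,z\cdot\xi\sigma}=\sum_{\sigma}e^{\frac{\beta}{2N}|\xi\sigma|^2},
\end{equation}
and the intensive free energy is $A_{P,N}=N^{-1}\ln Z$. The weights are independent. They are either standard Gaussian, with expectation $\E_G$, or Boolean (uniform on $\{\pm1\}$), with expectation $\E_B$.
\end{Definition}

Throughout, $\beta>0$ is fixed and $P/N\to\alpha\in(0,\infty)$. We take $N$ large, so that in particular $\alpha N/2\le P\le2\alpha N$. The positive constants $C,c$ depend only on $\alpha,\beta$ and may change from line to line.

\subsection{A brief digression on the mean}

The phase diagram was predicted by Amit, Gutfreund and Sompolinsky \cite{AGS}. A formula for the limit with Gaussian weights was announced by Camilli, Contucci and Mingione \cite{CCM}, and Barra and Durante \cite{BD} proved that the limit exists for both laws. Ali, Boursier, Chen, Ho, Issa and Mourrat \cite{Ali} identified both limits. We use three of their results \cite[Theorems 1.3 and 1.4, Corollary 1.5]{Ali}, and only for the Boolean machine.
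\begin{enumerate}
\item[(R1)] For every $h\in\R$ the following limit exists, and depends on $P$ only through $\alpha$:
\[
A_G(h)=\lim_{N\to\infty}\frac1N\E_G\ln\sum_\sigma\exp\Big(\frac{\beta}{2N}|\xi\sigma|^2+h\sum_i\sigma_i\Big).
\]
\item[(R2)] Let $\xi$ be Gaussian, let $\eta^1,\dots,\eta^k$ be independent Boolean vectors, and for $y\in\R^k$ put
\[
Z^{(k)}(y)=\sum_\sigma\exp\Big(\frac{\beta}{2N}|\xi\sigma|^2+\sqrt\beta\sum_{j=1}^ky_j\,\eta^j\cdot\sigma\Big).
\]
Then $N^{-1}\E\ln Z^{(k)}(y)$ converges, and its limit is at most $A_G(\sqrt\beta\,|y|)$.
\item[(R3)] The limit of $\E_BA_{P,N}$ is $\max_{0\le h\le\beta}\{A_G(h)-h^2/(2\beta)\}$. For $\beta\le1$ the maximum is attained only at $h=0$.
\end{enumerate}
The function $A_G$ is $1$-Lipschitz, so $A_G(h)-h^2/(2\beta)$ is strictly decreasing for $h\ge\beta$.

\subsection{A brief digression on the fluctuations}

Self-averaging for the Hopfield model goes back to Shcherbina and Tirozzi \cite{ST} and Bovier \cite{Bov}. The bound $\Var\ln Z\le CN$ for both laws is stated in \cite[Theorem 2.3]{BD}. At high temperature much more is known: Choo and Lee \cite{ChooLee} prove Gaussian fluctuations for generalized Hopfield models, and Du, Gong, Huang and Li \cite{DGHL} reach the critical point for symmetric perceptrons. At low temperature, Baik and Lee \cite{BL} found Tracy--Widom fluctuations of order $N^{1/3}$ when both layers are spherical. In that case $Z$ depends only on the spectrum of the weights.

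For the Sherrington--Kirkpatrick (SK) model at zero field, Chatterjee proved $\Var\ln Z=O(N/\ln N)$ \cite{Cha}, and Chen and Lam \cite{CL} extended superconcentration to other laws. Aronow and Lopatto \cite{AL} obtained polynomial bounds through a quantitative Parisi formula. The preprint \cite{OAI} shows that the variance is of order $N^{1/3}$ at low temperature. Our proof of Theorem~\ref{thm:main} uses no Parisi formula and no information on the overlaps.

Several ingredients below have earlier sources. The link between superconcentration and noise sensitivity through the Ornstein--Uhlenbeck semigroup is due to Chatterjee \cite{Cha}, who also used gauge symmetry to prove chaos in the Edwards--Anderson model \cite{ChaEA}. Commuting a derivative with a diffusion operator is the basic step of Bakry--\'Emery calculus \cite{BGL}. The replacement of the weights is a form of Lindeberg's method, used for spin glasses in \cite{CH}. Truncating the hidden units by rotation invariance appears in \cite{BD}, and sorting configurations by their large hidden units appears in \cite{Ali,BD}.

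\section{Restricted Boltzmann machines with Gaussian patterns}\label{sec:G}

\subsection{Preliminary definitions}

\begin{Definition}
Let $0<b\le a$. A function $F:\R^{P\times N}\to\R$ is \emph{$(a,b)$-admissible} if:
\begin{enumerate}
\item[(i)] it is convex;
\item[(ii)] it is unchanged when any one row or column of its argument changes sign;
\item[(iii)] almost everywhere, $\|\nabla F\|_*\le a$, and every row and column of $\nabla F$ has norm at most $b$.
\end{enumerate}
\end{Definition}

The hidden units in \eqref{eq:Z} are unbounded, so we introduce cutoffs. For both laws there is a constant $K_1$ such that $\Prob(\|\xi\|_\op>K_1\sqrt N)\le2e^{-N}$, and $\E\|\xi\|_\op^8\le CN^4$ \cite[Theorem 4.4.5]{Ver}.

\begin{Definition}
Let $K=(K_1\sqrt\beta+2\sqrt\alpha)^2$ and $\mathcal B=\{z:|z|^2\le KN\}$. For a bounded function $w\ge0$ on $\mathcal B$, put
\[
Z[w]=\sum_\sigma\int_{\mathcal B}d\gamma(z)\,w(z)\,e^{\sqrt{\beta/N}\,z\cdot\xi\sigma}.
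\]
The Gibbs average associated with $Z[1]$ is denoted by $\omega_{\mathcal B}$.
\end{Definition}

Under the Gibbs measure of \eqref{eq:Z}, given $\sigma$, the vector $z$ has the law of $\sqrt{\beta/N}\,\xi\sigma+g$ with $g$ standard Gaussian. Since $|g|^2\le2P$ with probability at least $1/2$, for both laws we have
\begin{equation}\label{eq:radial}
Z[1]\le Z\quad\text{always},\qquad Z\le2Z[1]\quad\text{with probability at least }1-2e^{-N}.
\end{equation}
Moreover $0\le\ln Z\le N\ln2+\beta\|\xi\|_\op^2/2$. If $w$ is the indicator of a subset of $\mathcal B$ of Gaussian measure at least $1/4$, then $|\ln Z[w]|\le CN+C\sqrt N\|\xi\|_\op$. Thus $\ln Z$ and all such $\ln Z[w]$ have fourth moments $O(N^4)$.

\subsection{Preliminary results}

The following inequality is the core of the paper. It holds for all $P$ and $N$, and its constants are absolute.

\begin{Theorem}\label{thm:main}
Let $F$ be $(a,b)$-admissible, let $\xi$ be standard Gaussian, and put $s=(a^2b)^{1/3}$. Then for every $n\ge0$,
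\begin{equation}\label{eq:main}
\ln\E e^{n(F-\E F)}\le410\,(n^2s^2+n^3s^3),\qquad \E e^{-n(F-\E F)}\le Ce^{Cn^2s^2}.
\end{equation}
In particular, $\Var F\le820\,a^{4/3}b^{2/3}$.
\end{Theorem}

The proof is in Appendix A. The Poincar\'e inequality gives $\Var F\le a^2$, so the gain is a factor $(b/a)^{2/3}$.

\begin{remark}\label{rem:sharp}
The exponent $2/3$ is optimal. Take $P=N$ and $b=4\sqrt{\ln N/N}$. Let $F(\xi)$ be the maximum of $u\cdot\xi u'$ over vectors $u,u'$ of norm at most one whose coordinates are bounded by $b$. This function is $(1,b)$-admissible. The top singular vectors of $\xi$ are uniform on the sphere, so $F=\|\xi\|_\op$ with probability tending to one. Since $N^{1/6}(\|\xi\|_\op-2\sqrt N)$ converges to a multiple of the Tracy--Widom law \cite{Joh}, we get $\Var F\ge cN^{-1/3}$. Hence no bound of the form $Ca^2(b/a)^p$ holds with $p>2/3$.
\end{remark}

The next lemma turns exponential moments into tail bounds.

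\begin{lemma}\label{lem:tails}
Let $N^{1/3}\le s\le N^{1/2}$ and $|f|\le CN$. Let $X,X_+,X_-$ be random variables such that $\E X^4\le CN^4$ and $X_-\le X$, and such that $X\le X_++C$ with probability at least $1-Ce^{-cN}$. Suppose that
\[
\E e^{\pm n(X_\pm-f)}\le Ce^{C(n^2s^2+n^3s^3)}\qquad\text{for }0\le n\le c.
\]
Then, with new constants, $\Var X\le Cs^2$ and $\Prob(|X-\E X|>xs)\le Ce^{-cx^{3/2}}$ for $0\le x\le N/s$.
\end{lemma}

\begin{proof}
For $1\le x\le N/s$, apply Markov's inequality with $n=c_0\sqrt x/s$. We have $n\le c_0$, and the exponent is $-c_0x^{3/2}+C(c_0^2x+c_0^3x^{3/2})$, which is at most $-c_0x^{3/2}/2$ for small $c_0$. Since $x^{3/2}\le N$, this gives $\Prob(|X-f|>xs)\le Ce^{-cx^{3/2}}$. In particular the event $|X-f|>N$ has probability at most $Ce^{-cN^{3/4}}$. By Cauchy--Schwarz it contributes $o(1)$ to $\E(X-f)^2$. Therefore $\E(X-f)^2\le Cs^2$, and $f$ may be replaced by $\E X$.
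\end{proof}

\begin{lemma}\label{lem:rot}
Let $O$ be a Haar orthogonal $P\times P$ matrix, independent of $\xi$, and let $K_2=2\sqrt{K/\alpha}$.
\begin{enumerate}
\item[(i)] For Gaussian weights, $Z[w]$ has the law of $Z[1]\,Y_w$, where $Y_w=\omega_{\mathcal B}(w(Oz))$.
\item[(ii)] Fix $z\in\mathcal B$ and put $u=Oz$. Then $\Prob(|u|_\infty>L)\le4Pe^{-L^2/(2K_2^2)}$ and $\E\sum_\mu u_\mu^4\le CN$. If $k\ge0$ and $k\delta^2K_2^2\le1/4$, then also
\begin{equation}\label{eq:quartic}
\E\Big[\ind\{|u|_\infty\le\delta\sqrt N\}\exp\Big(\frac kN\sum_\mu u_\mu^4\Big)\Big]\le2e^{Ck}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), replace $\xi$ by $O\xi$, which has the same law, and change variables from $z$ to $Oz$.

For (ii), write $u=|z|g/|g|$ with $g$ standard Gaussian. The event $|g|^2\ge P/2$ is independent of $u$ and has probability at least $1/2$. On this event $|u_\mu|\le K_2|g_\mu|$ for all $\mu$. Thus $\E\Phi(u)\le2\E\Phi(K_2g)$ for every $\Phi\ge0$ that is nondecreasing in each $|u_\mu|$, which gives the first two claims. For \eqref{eq:quartic}, take $\Phi(u)=\prod_\mu\exp\big(\frac kN\min\{u_\mu^4,\delta^2Nu_\mu^2\}\big)$. Using $e^y\le1+ye^y$ we find
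\[
\E\Phi(K_2g)\le\Big(1+\frac{kK_2^4}{N}\,\E\big[g_1^4e^{g_1^2/4}\big]\Big)^P\le e^{Ck}.\qedhere
\]
\end{proof}

\subsection{Main results}

From now on $s_N=N^{1/3}(\ln N)^{1/6}$.

\begin{Theorem}\label{thm:G}
For Gaussian weights and all $\alpha,\beta>0$,
\begin{equation}\label{eq:result}
\Var\ln Z\le Cs_N^2,\qquad \Prob\big(|\ln Z-\E\ln Z|>xs_N\big)\le Ce^{-cx^{3/2}}\quad(0\le x\le N/s_N).
\end{equation}
In particular, $\Var A_{P,N}\le CN^{-4/3}(\ln N)^{1/3}$.
\end{Theorem}

\begin{proof}
Let $L=2K_2\sqrt{\ln N}$, $w=\ind\{|z|_\infty\le L\}$ and $F=\ln Z[w]$. The function $F$ is convex and invariant under sign changes. Its gradient is a Gibbs average of the rank-one matrices $\sqrt{\beta/N}\,z\sigma^T$. Hence $F$ is admissible with
\[
a=\sqrt{\beta KN},\qquad b=\sqrt\beta\,\max\{L,\sqrt K\},\qquad(a^2b)^{1/3}\le Cs_N.
\]
Put $f_N=\E_GF$. By Lemma~\ref{lem:rot}(ii), $\E_OY_w\ge1/2$ for every $\xi$. Since $0\le Y_w\le1$, for $0\le n\le1$ we get $\E_OY_w^n\ge1/2$, and so $\E_GZ[1]^n\le2\,\E_GZ[w]^n$. Also $Z[1]^{-n}\le Z[w]^{-n}$. Theorem~\ref{thm:main} now gives
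\begin{equation}\label{eq:mgfG}
\E_Ge^{\pm n(\ln Z[1]-f_N)}\le Ce^{C(n^2s_N^2+n^3s_N^3)},\qquad0\le n\le1.
\end{equation}
By \eqref{eq:radial}, Lemma~\ref{lem:tails} applies with $X=\ln Z$ and $X_\pm=\ln Z[1]$.
\end{proof}

\section{Restricted Boltzmann machines with Boolean patterns}\label{sec:B}

\subsection{Preliminary definitions}

With Boolean weights, one hidden unit can take a value of order $\sqrt N$ and align the visible layer with its pattern. The row bound $b$ is then of the same order as $a$, and Theorem~\ref{thm:main} gives no gain. In view of (R3), we single out the phase in which such an alignment is unfavourable.

\begin{Definition}
The \emph{non-retrieval phase} $\mathcal N$ is the set of pairs $(\alpha,\beta)$ such that
\[
A_G(h)-\frac{h^2}{2\beta}<A_G(0)\qquad\text{for every }h>0.
\]
\end{Definition}

\begin{Definition}
For a positive random variable $W$, put $\phi_n(W)=n^{-1}\ln\E W^n$ for $n\ne0$, and $\phi_0(W)=\E\ln W$.
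\end{Definition}

Thus $\phi_n(Z)/N$ is the $n$-quenched free energy of \cite{ABT}.

\subsection{Preliminary results}

\begin{lemma}\label{lem:replace}
For every $\kappa>0$ there are $K_0,n_0>0$ with the following property. Let $\rho$ be a nonzero finite measure, and let $(X_\ell)$ be finitely many functions with $|X_\ell|\le\kappa$. Let $(\eta_\ell)$ and $(\eta'_\ell)$ be two i.i.d.\ families, each of them Boolean or standard Gaussian. Then for $|n|\le n_0$,
\[
\phi_n\Big(\int e^{\sum_\ell\eta_\ell X_\ell}\,d\rho\Big)\le\phi_n\Big(\int e^{\sum_\ell\eta'_\ell X_\ell+K_0\sum_\ell X_\ell^4}\,d\rho\Big).
\]
\end{lemma}

\begin{proof}
Let $u(y)=(e^{ny}-1)/n$, with $u(y)=y$ if $n=0$. Then $\phi_n(W)$ is an increasing function of $\E u(\ln W)$. We change one index at a time, conditionally on the other variables. By homogeneity it suffices to show, for a probability measure $\omega$ and a function $|X|\le\kappa$, that
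\begin{equation}\label{eq:onestep}
\E u\big(\ln\omega(e^{\eta X})\big)\le\E u\big(\ln\omega(e^{\eta'X+K_0X^4})\big).
\end{equation}
Put $f(x)=\ln\omega(e^{xX})$ and $m_4=\omega(X^4)$, and let $\omega_x$ be $\omega$ tilted by $e^{xX}$. Then
\[
|f(x)|\le\kappa|x|,\qquad e^{-2\kappa|x|}m_4\le\omega_x(X^4)\le e^{2\kappa|x|}m_4.
\]
The derivatives of $f$ are cumulants, so $|f^{(j)}(x)|\le C\omega_x(X^4)^{j/4}$ for $1\le j\le4$. For $|n|\le1$ it follows that $|(u\circ f)^{(4)}(x)|\le Ce^{3\kappa|x|}m_4$. The first three moments of $\eta$ and $\eta'$ agree, so Taylor's formula gives
\[
|\E u(f(\eta))-\E u(f(\eta'))|\le C_\kappa m_4.
\]
Adding $K_0X^4$ to the exponent raises $f(x)$ by at most $K_0\kappa^4$. By Jensen's inequality it raises it by at least $K_0e^{-2\kappa|x|}m_4$. If $|n|\le n_0=\min\{1,(K_0\kappa^4)^{-1}\}$, then $u'\ge e^{-1-\kappa|x|}$ on the interval involved. The right side of \eqref{eq:onestep} therefore exceeds $\E u(f(\eta'))$ by at least $K_0m_4\,\E e^{-1-3\kappa|\eta'|}$. This is at least $C_\kappa m_4$ when $K_0$ is large.
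\end{proof}

We apply the lemma with $X_{(\mu,i)}=\sqrt{\beta/N}\,z_\mu\sigma_i$, which is bounded on $\mathcal B$ by $\kappa=\sqrt{\beta K}$. The quartic term is then
\[
Q(z)=\frac{K_0\beta^2}{N}\sum_\mu z_\mu^4.
\]
Fix $\delta\in(0,\sqrt K)$ with $K_0\beta^2\delta^2K_2^2\le1/4$, and let $w_\delta=\ind\{|z|_\infty\le\delta\sqrt N\}$.

\begin{proposition}\label{prop:nocond}
For Boolean weights and $(\alpha,\beta)\in\mathcal N$, we have $Z[1]\le2Z[w_\delta]$ with probability at least $1-Ce^{-cN}$.
\end{proposition}

The proof is in Appendix B.

\subsection{Main results}

\begin{Theorem}\label{thm:B}
Let $(\alpha,\beta)\in\mathcal N$. Then \eqref{eq:result} holds for Boolean weights, and
\begin{equation}\label{eq:univ}
|\E_B\ln Z-\E_G\ln Z|\le C.
\end{equation}
\end{Theorem}

\begin{proof}
We first compare the two machines at arbitrary $(\alpha,\beta)$. Superscripts on $\phi_n$ indicate the law of the weights.

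\emph{Upper comparison.} By \eqref{eq:quartic}, $\E_OY_{w_\delta e^Q}\le C$ for every $\xi$. For $0\le n\le n_0$, Lemma~\ref{lem:replace}, Lemma~\ref{lem:rot}(i) and Jensen's inequality give
\begin{equation}\label{eq:up}
\phi_n^B(Z[w_\delta])\le\phi_n^G(Z[w_\delta e^Q])\le\phi_n^G(Z[1])+C.
\end{equation}

\emph{Lower comparison.} Apply Lemma~\ref{lem:replace} with $\eta$ Gaussian, $\eta'$ Boolean, and the factor $e^{-Q}$ included in $\rho$. This gives $\phi_{-n}^G(Z[e^{-Q}])\le\phi_{-n}^B(Z[1])$ for $0\le n\le n_0$. By Jensen's inequality,
\[
\ln Y_{e^{-Q}}\ge-\omega_{\mathcal B}(Q(Oz)),\qquad Y_{e^{-Q}}^{-n}\le\omega_{\mathcal B}(e^{nQ(Oz)}).
\]
Decrease $n_0$ so that $n_0K_0\beta^2KK_2^2\le1/4$. Then Lemma~\ref{lem:rot}(ii), with $\sqrt K$ in place of $\delta$, gives $\E_O\ln Y_{e^{-Q}}\ge-C$ and $\E_OY_{e^{-Q}}^{-n}\le C$. Hence
\begin{equation}\label{eq:low}
\E_B\ln Z[1]\ge\E_G\ln Z[1]-C,\qquad\E_BZ[1]^{-n}\le C\,\E_GZ[1]^{-n}.
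\end{equation}

\emph{Conclusion.} In $\mathcal N$, Proposition~\ref{prop:nocond} and \eqref{eq:radial} show that $Z\le4Z[w_\delta]$ with probability at least $1-Ce^{-cN}$. By \eqref{eq:mgfG}, \eqref{eq:up} and \eqref{eq:low}, Lemma~\ref{lem:tails} applies with $X=\ln Z$, $X_+=\ln Z[w_\delta]$, $X_-=\ln Z[1]$ and $f=f_N$. This proves \eqref{eq:result}.

By the fourth-moment bounds, events of probability $Ce^{-cN}$ contribute $o(1)$ to the means. So \eqref{eq:up} with $n=0$ gives
\[
\E_B\ln Z\le\E_B\ln Z[w_\delta]+C\le\E_G\ln Z+C.
\]
In the other direction, \eqref{eq:low} and \eqref{eq:radial} give $\E_B\ln Z\ge\E_G\ln Z[1]-C\ge\E_G\ln Z-C$.
\end{proof}

\begin{remark}
If $h=0$ is not a maximizer in (R3), the two means in \eqref{eq:univ} differ by a quantity of order $N$. So the validity of \eqref{eq:univ} is decided everywhere, except where $h=0$ is one of several maximizers.
\end{remark}

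\section{The signal and the noise}\label{sec:signal}

By (R3), the phase $\mathcal N$ contains the strip $\beta\le1$. This strip already includes the glassy interval $(1+\sqrt\alpha)^{-1}<\beta\le1$ of \cite{AGS}. We now show that at moderate load the noise prevails over the signal at every temperature.

\begin{proposition}\label{prop:region}
For all $\alpha,\beta,h>0$,
\[
A_G(h)\le A_G(0)+\frac{\pi h^2}{4\beta(1+\sqrt\alpha)}.
\]
Consequently, if $\alpha>(\pi/2-1)^2$, then $(\alpha,\beta)\in\mathcal N$ for every $\beta>0$.
\end{proposition}

\begin{proof}
Let $g\in\R^N$ be standard Gaussian and independent of $\xi$, and let $\eta_i=\operatorname{sign}g_i$. By sign symmetry, the field $h\sum_i\sigma_i$ in (R1) can be replaced by $h\,\eta\cdot\sigma$. Since $\eta=\sqrt{\pi/2}\,\E[g\,|\,\eta]$, Jensen's inequality shows that the expected free energy can only increase if we then replace it by $\sqrt{\pi/2}\,h\,g\cdot\sigma$. For $1<r<1+\sqrt\alpha$ we have
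\[
\sqrt{\pi/2}\,h\,g\cdot\sigma\le\frac{\beta r}{2N}(g\cdot\sigma)^2+\frac{\pi h^2N}{4\beta r}.
\]
Put $W_r=(\xi^T\xi+r\,gg^T)/N$. It suffices to prove that
\begin{equation}\label{eq:spike}
\limsup_{N\to\infty}\frac1N\E\ln\sum_\sigma e^{\beta\,\sigma\cdot W_r\sigma/2}\le A_G(0),
\end{equation}
and then to let $r$ increase to $1+\sqrt\alpha$. With $W_1$ in place of $W_r$, the left side equals $A_G(0)$, because $W_1$ describes a machine with $P+1$ patterns.

Order the eigenvalues decreasingly. The matrices $W_r$ and $W_1$ have the same rank, and interlacing gives $\lambda_j(W_r)\le\lambda_{j-1}(W_1)$ for $j\ge2$. The nonzero eigenvalues of $W_r$ are those of a sample covariance matrix with one population eigenvalue $r<1+\sqrt\alpha$ and all others equal to $1$. Hence $\lambda_1(W_r)\to(1+\sqrt\alpha)^2$ \cite{BS}. The extreme nonzero eigenvalues of $W_1$ converge to $(1\pm\sqrt\alpha)^2$, and the Marchenko--Pastur density is positive between these points \cite{BaiS}. So the largest gap between consecutive nonzero eigenvalues of $W_1$ tends to zero. It follows that
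\[
d_N=\max_j\big(\lambda_j(W_r)-\lambda_j(W_1)\big)\to0
\]
in probability, and in $L^1$ by the moment bounds on the norms.

The laws of $W_r$ and $W_1$ are invariant under orthogonal conjugation. We may therefore realize both with the same Haar eigenbasis, independent of the eigenvalues. Then $\sigma\cdot W_r\sigma\le\sigma\cdot W_1\sigma+Nd_N$ for every $\sigma$, and \eqref{eq:spike} follows.
\end{proof}

Some condition on the load is needed, since $\mathcal N$ excludes large $\beta$ when $\alpha<(\pi-2)^2/(8\pi)\approx0.052$ \cite[Proposition 1.6]{Ali}. If the hidden units are bounded, however, none of them can carry a macroscopic signal. Both the restriction to $\mathcal N$ and the logarithm then disappear.

\begin{corollary}\label{cor:bounded}
Let $\rho$ be a probability measure on $[-1,1]^N\times[-1,1]^P$ that is invariant under the sign change of each coordinate, and let $Z_\rho=\int e^{\sqrt{\beta/N}\,z\cdot\xi\sigma}d\rho(\sigma,z)$. For Gaussian or Boolean weights and all $\alpha,\beta>0$,
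\[
\Var\ln Z_\rho\le CN^{2/3},\qquad\Prob\big(|\ln Z_\rho-\E\ln Z_\rho|>xN^{1/3}\big)\le Ce^{-cx^{3/2}}\quad(0\le x\le N^{2/3}).
\]
For Gaussian weights we have in addition
\begin{equation}\label{eq:nquenched}
0\le\frac{\phi_n(Z_\rho)-\phi_0(Z_\rho)}{N}\le C\,(nN^{-1/3}+n^2),\qquad n\ge0.
\end{equation}
\end{corollary}

\begin{proof}
The function $\ln Z_\rho$ is admissible with $a=\sqrt{\beta P}$ and $b=\sqrt{\beta\max\{1,P/N\}}$, so $s\le CN^{1/3}$. Theorem~\ref{thm:main} and Jensen's inequality give \eqref{eq:nquenched}. The quartic term in Lemma~\ref{lem:replace} is now at most $K_0\beta^2P/N$. Hence $|\phi_n^B(Z_\rho)-\phi_n^G(Z_\rho)|\le C$ for $|n|\le n_0$. Since $|\ln Z_\rho|\le\sqrt{\beta P}\|\xi\|_\op$, Lemma~\ref{lem:tails} applies to both laws, with $X=X_\pm=\ln Z_\rho$ and $f=\E_G\ln Z_\rho$.
\end{proof}

The proof of Theorem~\ref{thm:main} also measures the sensitivity of these machines to noise in the weights. Take two Gaussian weight matrices whose corresponding entries have correlation $e^{-2t}$, with $0<t\le1$. Sample one replica from each machine, and let $q_{12}=\sigma^1\cdot\sigma^2/N$ and $p_{12}=z^1\cdot z^2/P$. The full average $\langle q_{12}p_{12}\rangle$ is the quantity $q(t)$ of Appendix A for $F=\ln Z_\rho$ and $n=0$. So \eqref{eq:qbound} gives, uniformly in $\beta$,
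\[
0\le\langle q_{12}p_{12}\rangle\le\frac{48}{\sqrt{\min\{N,P\}\,t^3}}.
\]
In this sense disorder chaos holds as soon as $t\gg N^{-1/3}$.

\section{Conclusions}\label{sec:concl}

We have lowered the bound on the variance of the extensive free energy from $O(N)$ to $O(N^{2/3}(\ln N)^{1/3})$. This holds everywhere for Gaussian weights, and throughout the non-retrieval phase for Boolean weights. In that phase the universality of the noise proposed in \cite{ABT} holds up to $O(1/N)$ in the quenched intensive free energy. For bounded symmetric units, which include the binary--binary machine, the variance is $O(N^{2/3})$ for both laws.

The results have three limits. They require zero thresholds, because the proof rests on sign symmetry. They give no improvement for the Boolean Hopfield model outside $\mathcal N$. Finally, the exponent is optimal for the general inequality (Remark~\ref{rem:sharp}), but we do not claim that it is optimal for a binary visible layer. The SK result \cite{OAI} suggests that the variance in the spin-glass phase is of order $N^{1/3}$, and this remains open.

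\section*{Appendix A. Proof of Theorem \ref{thm:main}}

The proof has five stages. We ($i$) smooth $F$ and express its exponential moments through a function $q(t)$. Then we ($ii$) bound the ground-state energy of a Schr\"odinger operator, ($iii$) deduce a differential inequality for $q$, and ($iv$) integrate it. Stage ($v$) treats the lower tail.

We call the rows and columns \emph{units} and denote them by $v$. We call the entries \emph{links} and denote them by $\ell$. We write $\ell\sim v$ if $\ell$ lies in $v$, and $\nabla_v$ for the gradient in these entries. Put $\varepsilon=b/a\le1$ and fix $n\ge0$.

\medskip
\noindent\emph{i. Smoothing.}
Let $T_th(\xi)=\E h(e^{-t}\xi+\sqrt{1-e^{-2t}}\,g)$, with $g$ a standard Gaussian matrix. Then $\partial_tT_th=-\mathcal L_0T_th$, where $\mathcal L_0=-\Delta+\xi\cdot\nabla$. For $t>0$ define
\[
F_t=T_tF,\qquad M=M_t=a^{-1}T_t\nabla F,\qquad\text{so that}\qquad\nabla F_t=ae^{-t}M.
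\]
The function $F_t$ is convex and invariant under sign changes of units. The matrix $M$ is smooth, with bounded derivatives of all orders. It satisfies $\|M\|_*\le1$, and its rows and columns have norm at most $\varepsilon$.

For bounded $h$ with values in a Euclidean space, Gaussian integration by parts gives
\[
\partial_\ell T_th=(e^{2t}-1)^{-1/2}\,\E\big[g_\ell\,h(e^{-t}\xi+\sqrt{1-e^{-2t}}\,g)\big].
\]
By Bessel's inequality, $\sum_\ell|\partial_\ell T_th|^2\le\sup|h|^2/(2t)$. We apply this to the row or column $v$ of $\nabla F/a$. Since $M$ is a multiple of a gradient, $\partial_\ell M_{\ell'}=\partial_{\ell'}M_\ell$. Therefore, at every point and for every unit $v$,
\begin{equation}\label{eq:influence}
\sum_{\ell\sim v}|\partial_\ell M|^2=\sum_{\ell'}\sum_{\ell\sim v}(\partial_{\ell'}M_\ell)^2\le\frac{\varepsilon^2}{2t}.
\end{equation}

Let $\pi=\pi_t$ be the probability measure proportional to $e^{nF_t}d\gamma$, and put
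\[
q(t)=\E_\pi|M|^2\le1.
\]
Integration by parts gives
\begin{equation}\label{eq:ibp}
\E_\pi[h\,\mathcal L_0f]=\E_\pi[\nabla h\cdot\nabla f]+n\,\E_\pi[h\,\nabla F_t\cdot\nabla f].
\end{equation}
Taking $h=1$ and $f=F_t$, we get $\partial_t\ln\E e^{nF_t}=-n^2\E_\pi|\nabla F_t|^2$. Hence
\begin{equation}\label{eq:rep}
\ln\E e^{n(F-\E F)}=n^2a^2\int_0^\infty e^{-2t}q(t)\,dt.
\end{equation}
If $nb>1$, the right side is at most $n^2a^2/2\le n^3s^3/2$, and the first bound in \eqref{eq:main} holds. From now on we assume $nb\le1$.

\medskip
\noindent\emph{ii. The ground state.}
Fix $t\in(0,1]$ and put
\[
\widehat M=\begin{pmatrix}0&M\\M^T&0\end{pmatrix},\qquad\lambda=\lambda(t)=\min\Big\{\frac{\sqrt t}{8\varepsilon},\ \frac{t}{32n^2b^2}\Big\},
\]
where the second entry is $+\infty$ if $n=0$. The matrix $\widehat M$ is indexed by the units. It has zero diagonal, operator norm at most $1$, and rows of norm at most $\varepsilon$. We claim that every bounded Lipschitz function $\psi:\R^{P\times N}\to\R^{P+N}$ satisfies
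\begin{equation}\label{eq:form}
\lambda\,\E_\pi[\psi\cdot\widehat M\psi]\le\E_\pi|\nabla\psi|^2+\E_\pi|\psi|^2.
\end{equation}

Write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(\pi)$. Consider the operator
\[
\mathcal H=\mathcal L-\lambda\widehat M,\qquad\mathcal L=\mathcal L_0-n\nabla F_t\cdot\nabla.
\]
By \eqref{eq:ibp} its quadratic form is $\|\nabla\psi\|^2-\lambda(\psi,\widehat M\psi)$. Multiplication by the square root of the Lebesgue density of $\pi$ transforms $\mathcal H$ into $-\Delta+|\xi|^2/4+U$. Here $U$ is a smooth symmetric matrix potential, and $U$ and each of its derivatives are $O(1+|\xi|)$. This perturbed harmonic oscillator has compact resolvent, and its eigenfunctions are Schwartz functions by the usual bootstrap in the Hermite--Sobolev scale. So $\mathcal H$ has a lowest eigenvalue $E_0$ of finite multiplicity, and all derivatives of its eigenfunctions lie in $L^2(\pi)$. Testing with a constant coordinate vector gives $E_0\le0$. The claim \eqref{eq:form} follows once we show that $E_0\ge-1$.

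\smallskip
\emph{Some ground state is odd with respect to one unit.}
Let $\xi^{(v)}$ be $\xi$ with the row or column $v$ negated. Let $D_v$ be the diagonal matrix with $-1$ in position $v$ and $1$ elsewhere. Then $F_t(\xi^{(v)})=F_t(\xi)$ and $\widehat M(\xi^{(v)})=D_v\widehat M(\xi)D_v$. The operators
\[
(G_v\psi)(\xi)=D_v\psi(\xi^{(v)})
\]
are thus orthogonal involutions that commute with each other and with $\mathcal H$. Each link belongs to exactly two units, and $\prod_vD_v=-I$. Therefore
\[
\prod_vG_v=-I.
\]
Choose a ground state $\psi$ with $\|\psi\|=1$ that is an eigenvector of every $G_v$. Then $G_v\psi=-\psi$ for at least one unit $v$, which we now fix. Let $\psi_v$ be the component of $\psi$ with index $v$, and let $\psi^\perp$ collect the other components. The function $\psi^\perp$ is odd in the variables $(\xi_\ell)_{\ell\sim v}$.

The function $\psi^\perp e^{nF_t/2}$ is odd in these variables too, so it has zero Gaussian mean in them. The Gaussian Poincar\'e inequality and the bound $|\nabla_vF_t|\le b$ give
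\[
\|\psi^\perp\|\le\|\nabla_v\psi^\perp\|+\frac{nb}2\|\psi^\perp\|.
\]
Since $nb\le1$, we obtain
\begin{equation}\label{eq:odd}
\|\psi^\perp\|\le2\|\nabla_v\psi\|.
\end{equation}

\smallskip
\emph{A ground state depends weakly on each unit.}
First, $\|\nabla\psi\|^2=E_0+\lambda(\psi,\widehat M\psi)\le\lambda$. Next, differentiating $\mathcal H\psi=E_0\psi$ gives
\[
(\mathcal H-E_0)\partial_\ell\psi+\partial_\ell\psi=n\sum_{\ell'}(\partial_\ell\partial_{\ell'}F_t)\,\partial_{\ell'}\psi+\lambda(\partial_\ell\widehat M)\psi.
\]
The right side has Euclidean norm at most $|\partial_\ell M|\,(na|\nabla\psi|+\lambda|\psi|)$ at every point. Take the scalar product with $\partial_\ell\psi$, use $\mathcal H-E_0\ge0$, and sum over $\ell\sim v$. By Cauchy--Schwarz and \eqref{eq:influence},
\[
\|\nabla_v\psi\|^2\le\frac{\varepsilon}{\sqrt{2t}}\,\|\nabla_v\psi\|\,\big(na\sqrt\lambda+\lambda\big).
\]
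With our choice of $\lambda$ this yields
\begin{equation}\label{eq:weak}
\|\nabla_v\psi\|\le nb\sqrt{\frac{\lambda}{2t}}+\frac{\lambda\varepsilon}{\sqrt{2t}}\le\frac18+\frac18=\frac14.
\end{equation}

\smallskip
\emph{The energy is close to zero.}
By \eqref{eq:odd} and \eqref{eq:weak}, $\|\psi^\perp\|\le1/2$, and hence $\|\psi^\perp\|\le\|\psi_v\|$. Multiply component $v$ of the eigenvalue equation by $\psi_v$ and integrate. Since $|(\widehat M\psi)_v|\le\varepsilon|\psi^\perp|$,
\[
E_0\|\psi_v\|^2=\|\nabla\psi_v\|^2-\lambda\big(\psi_v,(\widehat M\psi)_v\big)\ge-\lambda\varepsilon\|\psi_v\|\|\psi^\perp\|\ge-\lambda\varepsilon\|\psi_v\|^2.
\]
Thus $E_0\ge-\lambda\varepsilon\ge-1/8$, which proves \eqref{eq:form}.

\medskip
\noindent\emph{iii. $t$-streaming of $q$.}
Let $\mu_j$ be the singular values of $M$. The nonzero eigenvalues of $\widehat M$ are the nonzero $\pm\mu_j$. So its positive part $\widehat M_+$ satisfies
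\[
|\widehat M_+|^2=|M|^2,\qquad\operatorname{tr}(\widehat M_+\widehat M\widehat M_+)=\sum_j\mu_j^3\ge|M|^4.
\]
The last inequality is Cauchy--Schwarz combined with $\sum_j\mu_j\le1$. Taking the positive part is the Euclidean projection onto the positive semidefinite cone, so it is $1$-Lipschitz. Hence $|\nabla\widehat M_+|^2\le|\nabla\widehat M|^2=2|\nabla M|^2$ almost everywhere. Apply \eqref{eq:form} to each column of $\widehat M_+$ and sum. Since $\E_\pi|M|^4\ge q^2$, we get
\begin{equation}\label{eq:nash}
\lambda(t)\,q(t)^2\le2\,\E_\pi|\nabla M|^2+q(t),\qquad0<t\le1.
\end{equation}

Now put $m=|M|^2$, so that $|\nabla F_t|^2=a^2e^{-2t}m$. Differentiating both $M_t$ and $\pi_t$ and using \eqref{eq:ibp}, for every $t>0$ we find
\begin{align*}
q'(t)&=-2\,\E_\pi[M\cdot\mathcal L_0M]-n\,\E_\pi[(m-q)\,\mathcal L_0F_t]\\
&=-2\,\E_\pi|\nabla M|^2-2n\,\E_\pi[\nabla F_t\cdot\nabla m]-n^2a^2e^{-2t}\Var_\pi m.
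\end{align*}
The quantity $\nabla F_t\cdot\nabla m$ is a positive multiple of $\nabla F_t\cdot(\nabla^2F_t)\nabla F_t$, which is nonnegative by convexity. Therefore $q'\le-2\,\E_\pi|\nabla M|^2$. In particular $q$ is nonincreasing, and \eqref{eq:nash} becomes
\begin{equation}\label{eq:ode}
\lambda(t)\,q(t)^2\le-q'(t)+q(t),\qquad0<t\le1.
\end{equation}

\medskip
\noindent\emph{iv. Integration.}
Let $t\le1$ and suppose $q(t)>0$. On $(0,t]$ the function $y=1/q$ is nondecreasing, and $y'+y\ge\lambda$ by \eqref{eq:ode}. On $[t/2,t]$ we have $\lambda\ge\lambda(t)/2$. Integrating over this interval gives $\frac32y(t)\ge\frac t4\lambda(t)$. Hence
\begin{equation}\label{eq:qbound}
q(t)\le\frac6{t\lambda(t)}\le\frac{48\,\varepsilon}{t^{3/2}}+\frac{192\,n^2b^2}{t^2},\qquad0<t\le1,
\end{equation}
and this is trivially true when $q(t)=0$.

Put $\tau=\max\{\varepsilon^{2/3},nb\}\le1$. We use $q\le1$ on $(0,\tau]$, the bound \eqref{eq:qbound} on $[\tau,1]$, and $q\le q(1)\le240\tau$ on $[1,\infty)$. This gives
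\[
\int_0^\infty e^{-2t}q(t)\,dt\le\tau+\frac{96\,\varepsilon}{\sqrt\tau}+\frac{192\,n^2b^2}{\tau}+120\,\tau\le410\,\tau.
\]
Since $a^2\varepsilon^{2/3}=s^2$ and $a^2b=s^3$, the first bound in \eqref{eq:main} follows from \eqref{eq:rep}. Dividing it by $n^2$ and letting $n\to0$ gives $\Var F\le820\,s^2$.

\medskip
\noindent\emph{v. The lower tail.}
Paouris and Valettas \cite{PV} proved that every convex $F\in L^2(\gamma)$ satisfies
\[
\Prob\big(F<\E F-x\sqrt{\Var F}\big)\le e^{-cx^2},\qquad x>1,
\]
with an absolute constant $c>0$. Integrating this tail and using $\Var F\le820\,s^2$ gives the second bound in \eqref{eq:main}. \hfill$\square$

\section*{Appendix B. Proof of Proposition \ref{prop:nocond}}

We follow the decomposition by large hidden units of \cite{Ali,BD}. Since $(\alpha,\beta)\in\mathcal N$ and $A_G$ is continuous,
\[
\Gamma=A_G(0)-\max_{\delta\le r\le\sqrt K}\Big\{A_G(\sqrt\beta\,r)-\frac{r^2}2\Big\}>0.
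\]
Choose $\delta'\in(0,\delta]$ with $K_0\beta^2K\delta'^2\le\Gamma/2$, and let $k_0=\lfloor K/\delta'^2\rfloor$.

\medskip
\noindent\emph{i. Sectors.}
For a set $S$ of hidden units, let $w_S$ be the indicator of the event that $|z_S|\ge\delta\sqrt N$ and $|z_\mu|\le\delta'\sqrt N$ for all $\mu\notin S$. Suppose $z\in\mathcal B$ and $w_\delta(z)=0$. Then $w_S(z)=1$ for $S=\{\mu:|z_\mu|>\delta'\sqrt N\}$, and $1\le|S|\le k_0$. Hence
\begin{equation}\label{eq:sectors}
Z[1]-Z[w_\delta]\le\sum_{1\le|S|\le k_0}Z[w_S].
\end{equation}

\medskip
\noindent\emph{ii. The mean in one sector.}
Fix $S$ with $|S|=k\le k_0$. Condition on the rows in $S$, and apply Lemma~\ref{lem:replace} with $n=0$ to the remaining rows. On the support of $w_S$ in $\mathcal B$, the quartic term is
\[
\frac{K_0\beta^2}N\sum_{\mu\notin S}z_\mu^4\le K_0\beta^2\delta'^2KN\le\frac{\Gamma N}2.
\]
Now drop the constraints on the variables $z_\mu$ with $\mu\notin S$, and integrate them out. Writing $z_S=\sqrt N\,y$, we obtain
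\[
\frac1N\E_B\ln Z[w_S]\le\frac\Gamma2+\E\max_{\delta\le|y|\le\sqrt K}\Big\{\frac1N\ln Z^{(k)}(y)-\frac{|y|^2}2\Big\}+O\Big(\frac{\ln N}N\Big),
\]
where $Z^{(k)}$ is as in (R2), with $P-k$ Gaussian rows.

The function $N^{-1}\ln Z^{(k)}(y)$ is $\sqrt{\beta k}$-Lipschitz in $y$. For fixed $y$ its variance is $O(1/N)$, by the Gaussian Poincar\'e inequality in $\xi$ and the Efron--Stein inequality in $\eta$. Using a finite net in $y$, we may therefore exchange the maximum and the expectation with an error $o(1)$, and apply (R2). This gives
\[
\frac1N\E_B\ln Z[w_S]\le A_G(0)-\frac\Gamma2+o(1).
\]
The bound is uniform in $S$, because the left side depends only on $|S|\le k_0$.

\medskip
\noindent\emph{iii. Concentration.}
The lower comparison \eqref{eq:low} was proved without using this proposition. Together with \eqref{eq:radial} and (R1), it gives $N^{-1}\E_B\ln Z[1]\ge A_G(0)-o(1)$.

Each of the functions $\ln Z[1]$ and $\ln Z[w_S]$ is convex and $\sqrt{\beta KN}$-Lipschitz in $\xi$. By Talagrand's concentration inequality for convex functions of Boolean variables \cite[Theorem 5.2.16]{Ver}, each deviates from its mean by more than $\Gamma N/8$ with probability at most $Ce^{-cN}$. There are at most $P^{k_0}$ sets $S$. So, with probability at least $1-Ce^{-cN}$, the right side of \eqref{eq:sectors} is at most
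\[
P^{k_0}e^{-\Gamma N/4+o(N)}Z[1]\le\tfrac12Z[1].
\]
On this event $Z[1]\le2Z[w_\delta]$. \hfill$\square$

\end{document}
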